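\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sch}{\mathsf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\hy}{\hat y}
\newcommand{\hw}{\hat w}
\newcommand{\hM}{\hat M}
\newcommand{\Up}{\Upsilon}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\title{The Lorentzian Lichnerowicz conjecture in dimension three}
\author{Claude}
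\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth closed Lorentzian $3$-manifold with an essential conformal group is conformally flat. The metric need not be analytic, and the group may be discrete. We also determine the geometry of the non conformally flat $3$-manifolds whose conformal group is noncompact.
\end{abstract}

\maketitle

\section{Introduction}

A group of conformal transformations is \emph{essential} if it preserves no metric in the conformal class. This paper settles the three-dimensional case of the following question of D'Ambra and Gromov, known as the \emph{Lorentzian Lichnerowicz conjecture}. Manifolds are connected, and smooth means $C^\infty$.

\begin{question}[\cite{DG}]\label{q}
Is every closed Lorentzian manifold of dimension $n\geq3$ with an essential conformal group conformally flat?
\end{question}

The model for this question is the theorem of Ferrand and Obata \cite{Fe,Ob}: the round sphere is the only essential closed Riemannian manifold. Frances showed that essential closed Lorentzian manifolds come in infinitely many topological types \cite{Fr1}, so that only a local conclusion can be expected. He then showed in \cite{Fr3} that even the local conclusion fails in every signature $(p,q)$ with $2\le p\le q$. This left the Lorentzian case.

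Positive answers are known under additional hypotheses. Pecastaing treated essential actions of connected simple groups \cite{P2}, and Melnick and Pecastaing treated analytic manifolds with finite fundamental group \cite{MP}. Locally homogeneous structures are studied in \cite{Me,LMZ}, and zeros of analytic conformal vector fields in \cite{DFMPZ}. The result closest to ours is the following.

\begin{theorem}[Frances--Melnick \cite{FM}]\label{fm}
A closed real-analytic Lorentzian $3$-manifold is conformally flat if the identity component of its conformal group is essential.
\end{theorem}

Both restrictions matter in the proof. The identity component provides a global vector field, and analyticity spreads flatness and local symmetries from an open set to the whole manifold. A smooth metric could a priori be flat where the dynamics accumulates, and curved on a wandering open set. We remove both restrictions.

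\begin{theorem}\label{main}
Let $(M,g)$ be a smooth closed Lorentzian $3$-manifold. If $\Conf(M,g)$ is essential, then $(M,g)$ is conformally flat.
\end{theorem}

Since compact groups are inessential, this follows from a stronger statement.

\begin{theorem}\label{strong}
Let $(M,g)$ be a smooth closed Lorentzian $3$-manifold which is not conformally flat. If $\Conf(M,g)$ is noncompact, then $[g]$ contains a locally homogeneous metric which is preserved by all local conformal transformations.
\end{theorem}

Closed Lorentzian $3$-manifolds with a noncompact \emph{isometry} group were classified by Frances \cite[Theorems A and C]{Fr4}. In the oriented and time-oriented case, the locally homogeneous ones are flat or belong to the two families below.

\begin{corollary}
Under the hypotheses of Theorem \ref{strong}, a cover of $M$ of degree at most four is one of the following:
\begin{enumerate}
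\item a quotient of $\widetilde{\mathrm{PSL}}(2,\RR)$, conformally modelled on a left-invariant metric on this group;
\item a parabolic torus bundle, conformally modelled on the Lorentz--Heisenberg metric.
\end{enumerate}
In particular, a smooth closed Lorentzian $3$-manifold with finite fundamental group has a compact conformal group.
\end{corollary}

For the last assertion, recall that a closed simply connected Lorentzian manifold is never conformally flat, because the universal cover of Einstein's universe is noncompact.

We do not settle Question \ref{q} in dimension $n\geq4$. The last step of our proof uses the fact that a torus is a hypersurface.

The proof starts from a generic point where the Cotton tensor is nonzero. If the local isotropy there is noncompact, the local geometry propagates to all of $M$ (Section \ref{s.iso}). Otherwise a neighbourhood of the point wanders, and Section \ref{s.wand} shows that this is impossible. We find a recurrent flow by null geodesics, and prove by a causality argument that its orbits fill up tori. Every large element of the group contracts this flow. So does its inverse, and the homology of the tori gives a contradiction.

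\section{Geometric preliminaries}

It suffices to prove Theorem \ref{strong} on the cover of orientations and time orientations, to which all conformal maps lift. So we assume that $M$ is oriented and time-oriented, and we let $G\subset\Conf(M,g)$ be the subgroup preserving both. It is noncompact. We fix a future unit timelike field $\xi$, and measure lengths with the Riemannian metric $g+2\xi^\flat\otimes\xi^\flat$. Constants implicit in $O(\cdot)$, $\lesssim$, $\asymp$ never depend on the element of $G$ under consideration.

\subsection{The Cotton tensor and null geodesics}
Let $\Sch$ be the Schouten tensor, and $C$ the Hodge dual of $d^\nabla\Sch$. The Cotton tensor $C$ is symmetric, trace-free and divergence-free. It vanishes if and only if $g$ is conformally flat. If $\tilde g=\lambda^2g$ and $\Up=d\log\lambda$, then $\tilde C=\lambda^{-1}C$ and
\begin{equation}\label{change}
\begin{split}
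\tilde\nabla_YW&=\nabla_YW+\Up(Y)W+\Up(W)Y-g(Y,W)\Up^\sharp,\\
\nabla\Up&=\Sch-\tilde\Sch+\Up\otimes\Up-\tfrac12g(\Up,\Up)g.
\end{split}
\end{equation}
A \emph{null frame} is a positive basis $(z,e,n)$ with $z$ future-directed, $g(z,n)=g(e,e)=1$, and all other products zero. Put
$$C_0=C(z,z),\ C_1=C(z,e),\ C_2=C(e,e),\ C_3=C(e,n),\ C_4=C(n,n).$$
We call $\RR z$ a \emph{root of order $m$} if $C_m$ is the first nonzero component. A nonzero $C$ is a binary quartic, so it has at most one root of order $\geq3$.

Affine parameters of a null geodesic change by $d\tilde s=\lambda^2ds$. If the tangent is a root of constant order $m$, and $C_m$ is computed in a parallel frame, it follows that
\begin{equation}\label{density}
C_m\,|ds|^{(5-m)/2}\quad\text{is conformally invariant, up to a constant factor.}
\end{equation}
Null geodesics also carry conformally invariant \emph{projective parameters} \cite{Ma,Fr3}, in which conformal maps are homographies. We normalize them to agree with an affine parameter to second order at the origin. There is $\delta_0>0$ such that every null geodesic of $M$ with unit initial speed has such a parameter on $[-\delta_0,\delta_0]$, with speed between $1/2$ and $2$. We decrease $\delta_0$ when needed.

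\subsection{The Cartan bundle}
Let $\pi:\hM\to M$ be the normal Cartan bundle, with structure group $P=\mathrm{CO}_0(1,2)\ltimes\RR^3$ and connection $\omega$ with values in $\mathfrak{so}(2,3)$ \cite{CS}. A point of $\hM$, called a \emph{frame}, consists of the $1$-jet of a metric in $[g]$ and a null frame for it. The group $G$ acts freely and properly on $\hM$, and the curvature $\kappa$ of $\omega$ is the Cotton tensor.

Let $E_v,E_x,E_u\in\mathfrak{so}(2,3)$ be the translations corresponding to $z,e,n$, and let $S_v,S_x,S_u$ be the dual basis of the nilradical $\mathfrak p_+$ of $\mathfrak p$. Let $N$ generate the null rotations fixing $z$. For positive numbers with $\nu\alpha=\lambda^2$, the diagonal element $\ba(\nu,\lambda,\alpha)\in P$ multiplies
$$E_v,\ E_x,\ E_u,\ N,\ S_u\qquad\text{by}\qquad \nu,\ \lambda,\ \alpha,\ \lambda/\alpha,\ 1/\alpha .$$
These elements form a group $A$. We write $\exp(\hy,Y)$ for the time-one flow of $\omega^{-1}(Y)$. It commutes with $G$, and $\exp(\hy\bp,Y)=\exp(\hy,\Ad(\bp)Y)\bp$. A curve in $\hM$ is determined by its origin and its development in $\mathrm{SO}(2,3)$. Hence identities of the form $\bp\, e^{tY}=e^{t'(t)Y'}\bp(t)$ in this group transfer to $\hM$.

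\begin{lemma}\label{finite}
If a curve $[0,1)\to\hM$ has finite length for $\omega$, and its projection has finite length in $M$, then it converges.
\end{lemma}

\begin{proof}
Write it as $c_0(t)\bp(t)$, where $c_0$ is a convergent lift of finite length. The developments of both curves converge and differ by $\bp(t)$. So $\bp(t)$ converges.
\end{proof}

\subsection{Generic points}
Let $\Phi_j$ be the $P$-equivariant map on $\hM$ formed by $\kappa$ and its derivatives of order $\le j$ along the fields $\omega^{-1}(Y)$. Take the largest rank of $d\Phi_j$, over all $j$ and all frames, and suppose it is attained for $j=r$. Let $U\subset M$ be the open set over which $\Phi_r$ has this rank, and put $\Phi=\Phi_{r+1}$. \emph{Whether a point lies in $U$ depends only on the value of $\Phi$ above it.} Since $M$ is not conformally flat, $C\neq0$ on a dense subset of $U$.

We use Cartan's theorem on parallelisms in the following form (\cite[Ch.~14]{Ol}; see also \cite{G,P1}). On $U$, the local conformal vector fields form a locally constant sheaf of Lie algebras $\fk$, whose lifts span $\ker d\Phi$. Thus nearby frames with the same value of $\Phi$ are related by the flow of a small element of $\fk$. The orbits of $\fk$ in $U$ are called \emph{local orbits}.

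\begin{lemma}\label{cont}
Let $X$ be a conformal manifold locally isomorphic to open subsets of $U$. Let $c:[0,1]\to X$ be a smooth path in a local orbit, with a lift $\hat c$. Suppose that a germ $\Theta$ of conformal map $X\to M$ has been continued along $c([0,1))$. If $\Theta(\hat c(t))$ converges, then the continuation extends to $c(1)$.
\end{lemma}

\begin{proof}
At the limit, $\Phi$ has the same value as at $\hat c(1)$, so the limit lies over $U$. For $t$ near $1$, $\Theta$ identifies the algebras $\fk$ near the two endpoints. Write $c(1)=e^Wc(t)$ with $W\in\fk$ small. Then $e^{\Theta_*W}\circ\Theta\circ e^{-W}$ is the required germ.
\end{proof}

Call a point of $U$ \emph{proper} if $\Phi$ maps a local section of $\hM$ around it into a compact semialgebraic set $\mathcal K$ such that $\{\bp\in P:\bp\mathcal K\cap\mathcal K\ne\emptyset\}$ is compact. This does not depend on the section.

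\begin{lemma}\label{dicho}
There is a nonempty open set $B\subset U$ on which $C\neq0$, and on which either the stabilizers of $\Phi$ in $P$ are all noncompact, or all points are proper.

If $L$ is a compact set of proper points and $f_k\to\infty$ in $G$, then each point of $M$ lies in finitely many $f_kL$. In particular $\vol(f_kL)\to0$.
\end{lemma}

\begin{proof}
The values $\zeta$ with compact stabilizer form a semialgebraic set. Choose semialgebraically one point $\sigma(\zeta)$ in each of its orbits \cite[Ch.~6]{vdD}. The function $\max\{|\bp|+|\bp^{-1}|:\bp\,\sigma(\zeta)=\zeta\}$ is semialgebraic, hence continuous on the cells of a finite decomposition, and compact semialgebraic subsets of these cells can serve as $\mathcal K$. Decompose the complementary set into cells too. Along a local section, $\Phi$ maps some nonempty open set into a single cell. This proves the first assertion.

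If $f_ky_k=w$ with $y_k\in L$ for infinitely many $k$, properness shows that these $f_k$ send bounded frames over $y_k$ to bounded frames over $w$. This contradicts $f_k\to\infty$.
\end{proof}

\section{Noncompact isotropy implies local homogeneity}\label{s.iso}

We prove Theorem \ref{strong} in the first case of Lemma \ref{dicho}. Shrink $B$ so that the local orbits have constant dimension. The isotropy algebra $\mathfrak i\subset\fk$ of a point then acts trivially on the normal space of its orbit. It generates a noncompact group, since the stabilizers have finitely many components.

\subsection{The local geometry}
If $S\in\mathfrak i\cap\mathfrak p_+$, then $[S,E]$ annihilates $C$ for every translation $E$. For $S\neq0$, one of these brackets is the identity or is conjugate to $\operatorname{diag}(0,1,2)$, and both act invertibly on Cotton tensors. So $\mathfrak i$ embeds in the annihilator of $C$ in $\mathfrak{co}(1,2)$.

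Suppose that an element of $\mathfrak i$ has nonzero trace. Then $C$ is a weight vector for a boost, and up to a factor the element is $\operatorname{diag}(4,1,-2)$ or $\operatorname{diag}(5,2,-1)$. Hence the orbit is open. The adjoint action on $\fk$ has these three eigenvalues on $\fk/\mathfrak i$, and eigenvalues among $0,\pm3$ on $\mathfrak i$. No sum of two distinct ones among the three is an eigenvalue. The three eigenvectors therefore commute, and $B$ has a conformally flat open subset, a contradiction.

After shrinking $B$, the algebra $\mathfrak i$ is thus generated by a boost at every point, or by a null rotation at every point. So $\fk$ preserves a metric $g_0\in[g]$, and $\pm C$ is the trace-free part of $\theta\otimes\theta$, where $\theta=Z^\flat$ and $Z$ is an invariant spacelike or null field. As $\nabla Z$ commutes with $\mathfrak i$,
$$\nabla_YZ=aY+b\,Z\times Y+c\,\theta(Y)Z,\qquad \Sch=k_1g_0+k_2\,\theta\otimes\theta .$$
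The coefficients are $\fk$-invariant functions, and the differential of any invariant function is proportional to $\theta$.

If $Z$ is spacelike, normalize $g_0$ by $g_0(Z,Z)=1$. Then $a+c=0$, and $\dv C=0$ gives $a=0$. So $Z$ is a Killing field. It annihilates the invariant functions, which are therefore constant.

If $Z$ is null, then $a=0$, and $k_1$ is constant by the Bianchi identity. Since $C\ne0$, we have $b\neq0$. Replacing $g_0$ by $\psi^2g_0$, with $\psi$ invariant, divides $b$ by $\psi$. We normalize $g_0$ by $|b|=1$. Differentiating $\nabla Z$ gives
$$R(Y,W)Z=\pm\big(\theta(W)Y-\theta(Y)W\big)+c\,d\theta(Y,W)Z .$$
By the form of $\Sch$, the left side is a multiple of $\theta(W)Y-\theta(Y)W$. As $d\theta\neq0$, we get $c=0$, and $Z$ is a Killing field. The same argument applies to $\psi Z$ for every invariant $\psi$, so these functions are again constant.

In both cases $g_0$ is locally homogeneous and is determined by the conformal structure. Moreover $\nabla_YZ=b\,Z\times Y$, and $b,k_1,k_2$ are constant.

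\subsection{The local geometry propagates}
The set of points over which $\Phi$ lies in the same $P$-orbit as over $B$ is open. Let $U_1$ be one of its components meeting $B$. The metric $g_0$ extends to $U_1$.

Let $\gamma$ be a compact null geodesic segment of $M$ which lies in $U_1$, except perhaps for its final point. Let $s$ be its $g_0$-affine parameter. In a parallel null frame with $z=\dot\gamma$, we have $Z(s)=e^{\pm bsN}Z(0)$. The first nonzero component of $C$ is therefore constant. Since the density \eqref{density} is bounded when expressed with $g$, the parameter $s$ is bounded.

The parallel frame, with the $1$-jet of $g_0$, is thus a curve of finite length in $\hM$. It converges by Lemma \ref{finite}. Along it $\Phi(s)=e^{\pm bsN}\Phi(0)$, so the final point lies in $U_1$. Any two points are joined by a broken null geodesic, hence $U_1=M$. The metric $g_0$ satisfies Theorem \ref{strong}.

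\section{There is no wandering curved open set}\label{s.wand}

From now on all points of $B$ are proper, and we look for a contradiction. We shrink $B$ freely. Fix $f_k\to\infty$ in $G$.

\subsection{Estimates where the volume is contracted}
For $f\in G$, write $f^*g=\lambda^2g$, $\|Df\|=\lambda\mu$ and $\Up=d\log\lambda$. We add an index $k$ when $f=f_k$. Where $\mu>1$, there is a smooth null frame with
$$\xi=(z-n)/\sqrt2,\qquad |f_*z|=\lambda/\mu,\quad|f_*e|=\lambda,\quad|f_*n|=\lambda\mu .$$
Put $p=\Up(z)$ and $q=\Up(e)$. The invariance of $C$ gives
\begin{equation}\label{cotton}
|C(Y,W)|\lesssim\lambda\,|f_*Y|\,|f_*W| .
\end{equation}
So $\lambda^3\mu^2\gtrsim1$ on $B$, and $C_0,C_1,C_2=O(\lambda^3)$.

By Lemma \ref{dicho} we may assume that $\lambda_k\to0$ almost everywhere on $B$. Hence $C$ has a root $\ell$ of order $m\geq3$ at every point of $B$. We may assume that $m$ is constant, so that $\ell$ is smooth. \emph{Where $\lambda$ is small, $z$ is close to $\ell$.} The stabilizers of $\Phi$ are compact and fix a null direction, so they are trivial.

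\begin{lemma}\label{est}
At points of $B$ where $\lambda$ is small enough, $|\Up|\lesssim\lambda\mu$ and $|p|\lesssim1$. Starting from such a point, follow the one of the fields $\pm e$ along which $\lambda$ does not increase initially, for a fixed small time. Then $\lambda$ increases by at most a bounded factor, and the Jacobian of this flow is $\gtrsim q^2$.
\end{lemma}

\begin{proof}
Take a null geodesic $\gamma$ through the point, along which $|C(\dot\gamma,\dot\gamma)|\gtrsim1$ on a fixed interval. In projective parameters $f$ reads $h(s)=as/(1-bs)$, with $a\le\lambda\mu$ and $b=\Up(\dot\gamma)$. Suppose $|b|\gg\lambda\mu$. On the side $bs\le0$, $h$ stays in $[-\delta_0,\delta_0]$. At the end of the interval both $h'$ and $\lambda$ are small, contradicting \eqref{cotton}. Three independent directions give $|\Up|\lesssim\lambda\mu$.

Write $\nabla z=\eta_0z+\eta_1e$ and $\nabla n=-\eta_0n+\eta_2e$. Since $\nabla\xi$ is bounded, so are $\eta_0$ and $\eta_1-\eta_2$. The same fact at the image point reads, by \eqref{change},
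\begin{multline*}
\mu\big[\eta_1(Y)+p\,g(Y,e)-q\,g(Y,z)\big]\\
-\mu^{-1}\big[\eta_2(Y)+\Up(n)g(Y,e)-q\,g(Y,n)\big]=O(|f_*Y|).
\end{multline*}
Hence $\eta_1(z)=O(\lambda/\mu)$ and $\eta_1(n)=q+O(\lambda)$, and
\begin{equation}\label{ode1}
\eta_1(e)=-p+O(\lambda/\mu),\qquad \dv e=-\eta_2(z)-\eta_1(n)=-q+O(1).
\end{equation}
Substituting in the second equation of \eqref{change} gives
\begin{equation}\label{ode2}
e(p)=\Sch(e,z)+\eta_0(e)p+O(\lambda^2),\qquad e(q)=\tfrac12q^2+O(1+p^2).
\end{equation}
These formulas hold for either sign of $e$. Choose it so that $q\le0$ initially.

During a time $\epsilon/(1+|p|)$, $p$ varies by $O(1)$ and $q$ stays below $O(1+|p|)$, so $\lambda$ stays small. If $|p|$ were large, $z$ would turn through a definite angle in this short time, by \eqref{ode1}. This is impossible since $z$ stays close to $\ell$. So $p$ is bounded. The function $\psi=\exp(-\frac12\int q)$ now satisfies $\ddot\psi=O(\psi)$, $\psi(0)=1$ and $\dot\psi(0)=|q|/2$. Finally, $\lambda$ is multiplied by $\psi^{-2}$, and the Jacobian is $\asymp\psi^2$.
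\end{proof}

In particular, the set where $\lambda$ is small and $|q|\ge L$ has volume $O(L^{-2})$. So almost every point of $B$ is \emph{typical}: along some subsequence, $\lambda_k\to0$ and $q_k$ is bounded there.

Suppose that $\lambda_k\to0$ and $q_k$ is bounded at points $y_k\to y\in B$. Let $\hy_k$ consist of $(z,e,n)$ and the $1$-jet of $e^{2\phi}g$, where $\phi(y_k)=0$ and $d\phi$ has components $(p,q,0)$. By Lemma \ref{est}, the $\hy_k$ are bounded, and $f_k\hy_k=\hw_k\ba_k$ with $\hw_k$ bounded and $\ba_k=\ba(\lambda_k/\mu_k,\lambda_k,\lambda_k\mu_k)$. Thus
\begin{equation}\label{hol}
f_k\exp(\hy_k,Y)=\exp(\hw_k,\Ad(\ba_k)Y)\,\ba_k .
\end{equation}
For $(s,t)$ in any compact set and $k$ large, $\exp(\hy_k,sE_x+tE_v)$ is therefore defined. We call its projection a \emph{plaque}. Formula \eqref{hol} is the propagation of holonomy of \cite{Fr2,MP}, and plaques play the role of Zeghib's approximately stable leaves \cite{Z}.

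\subsection{The line field $\ell$ is parallel}

\begin{proposition}\label{walker}
There are coordinates on $B$ in which $[g]$ contains a metric
$$g_0=2\,du\,dv+dx^2+H(u,x,v)\,du^2,\qquad \ell=\RR\partial_v .$$
If $g=g_0$ on $B$, then $p_k(y_k)\to0$ whenever $\lambda_k(y_k)\to0$.
\end{proposition}

\begin{proof}
Suppose $\lambda_k(y_k)\to0$. Since $p$ is bounded, the null geodesic from $y_k$ in direction $z$ satisfies $\lambda\to0$ and $|f_{k*}\dot\gamma|\lesssim\lambda$ on a fixed interval. Its limit is therefore tangent to $\ell$. By density, $\ell$ is geodesic.

Rescale $g$ so that the expansion $g(\nabla_ez,e)$ of $\ell$ vanishes. Then $\ell$ is parallel along $\ell^\perp$, which is integrable. Along the $e$-orbits of Lemma \ref{est}, $z$ converges uniformly to $\ell$. By \eqref{ode1}, the integrals of $p$ over subintervals tend to $0$. By \eqref{ode2}, $p$ is uniformly Lipschitz there. Hence $p\to0$, and \eqref{ode2} gives $\Sch(\ell,\ell^\perp)=0$ in the limit. (The equality $\Sch(\ell,\ell)=0$ follows from the vanishing of the expansion.)

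Now let $(z,e,n)$ be a smooth null frame with $z\in\ell$, parallel along $\ell$. The function $\rho=g(\nabla_nz,e)$ satisfies $z(\rho)=g(R(z,n)z,e)=\pm\Sch(z,e)=0$. We can therefore solve $z(\phi)=0$, $e(\phi)=\rho$, and $\ell$ is parallel for $e^{2\phi}g$. Walker's theorem \cite{W} gives the coordinates.
\end{proof}

We take $g=g_0$ on $B$, with $\partial_v$ future-directed. By \eqref{change}, such a \emph{Walker metric} is unique up to a factor depending on $u$. The levels of $u$ are called \emph{leaves}. Let $\bs$ be the section of $\hM$ given by $g_0$ and $(z,e,n)=(\partial_v,\partial_x,\partial_u-\frac H2\partial_v)$. One computes $\nabla z=\frac12H_v\,du\otimes z$ and $\nabla e=\frac12H_x\,du\otimes z$. The nonzero components of $\Sch$ are
$$\Sch(z,n)=-\Sch(e,e)=\tfrac14H_{vv},\quad\Sch(e,n)=\tfrac12H_{vx},\quad\Sch(n,n)=-\tfrac12H_{xx}.$$
The vanishing of $C_1$ and $C_2$ says that $H_{vv}$ depends only on $u$. Moreover
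\begin{equation}\label{cw}
\pm C_3=\tfrac14H_{vvu}+\tfrac12H_{vxx},\qquad \pm C_4=\tfrac12H_{xxx}\ \text{ if }H_v\equiv0 .
\end{equation}
Since $\dv C=0$, the component $C_m$ does not depend on $v$.

We shall use the groups and the Lie algebra
$$Q=A\exp\langle N,S_x,S_u\rangle,\qquad Q_0=A\exp\langle N,S_u\rangle,\qquad\fn=\langle E_v,E_x,N,S_u\rangle.$$
Modulo $S_u$, we have $\bs^*\omega(\partial_v)\equiv E_v$ and $\bs^*\omega(\partial_x)\equiv E_x\pm\frac14H_{vv}S_x$. So for $\hy\in\bs Q$, the curve $\exp(\hy,sE_x)$ stays in $\bs Q$, over a leaf. Modulo the abelian ideal $\langle E_v,N,S_u\rangle$ of $\mathfrak q+\fn$, it is computed in the $\mathfrak{sl}_2$ generated by $E_x$ and $S_x$. Thus $j=ds/dx$ is a polynomial of degree $\le2$ in $s$, and along the curve
\begin{equation}\label{leaf}
C_m=\text{const}\cdot j^{-3}\,C_m(\bs),\qquad E_uC_3=\pm(j'/j)\,C_4\ \text{ if }m=4 .
\end{equation}
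The second formula is \eqref{change} for the metric $j^2g_0$. If $H_{vv}=0$, then $x$ is a homographic function of $s$. The polynomial $j$ is constant exactly when $H_{vv}=0$ on the leaf and $\hy\in\bs Q_0$.

\begin{lemma}\label{centre}
Suppose that $H_{vv}=0$, $m=4$, and $C_4(\bs)$ depends only on $u$. Suppose also that $H_{vx}$ vanishes everywhere or nowhere. Then the conformal structure determines a section $(x-x_0(u))\partial_x$ of $\ell^\perp/\ell$.
\end{lemma}

\begin{proof}
By \eqref{cw}, $H_{vx}$ depends only on $u$. The curvature of the line bundle $\ell$ is $\frac12H_{vx}\,dx\wedge du$. If it is nonzero, the conditions $|C_4|=|H_{vx}|=1$ determine $g_0$ and $du$, hence $\partial_v$ and $H_v$. Take $(H_v/H_{vx})\partial_x$.

Otherwise we may assume $H_v=0$. The constant multiples of $\partial_v$ are then the parallel sections of $\ell$ for every Walker metric. Requiring $C_4$ to be constant determines $g_0$ up to a constant, hence its Ricci tensor $-\frac12H_{xx}du^2$. Take $(H_{xx}/H_{xxx})\partial_x$.
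\end{proof}

\subsection{The lines of $\ell$ are recurrent}
The \emph{line} through $y\in B$ is the null geodesic $\gamma_y(v)=\pi\exp(\bs(y),vE_v)$.

\begin{lemma}\label{lines}
Let $y$ be typical.
\begin{enumerate}
\item Along $\exp(\bs(y),vE_v)$, the map $\Phi$ is polynomial, the tangent to $\gamma_y$ is a root of order $m$, and $C_m$ is constant.
\item For every $f\in G$, we have $f\bs(y)=\hw\,\ba(\nu,\lambda,\alpha)\,\bn$, where $\hw$ lies in a fixed compact set, $\bn\in Q$ is unipotent, and $\nu=|f_*\partial_v|$.
\item The line $\gamma_y$ is defined on $\RR$ and is not closed.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{hol}, $\Phi(\exp(\hy_k,vE_v))=\ba_k^{-1}\Phi(\exp(\hw_k,v\lambda_k\mu_k^{-1}E_v))$. The norm of $\ba_k^{-1}$ is at most a fixed power of $\mu_k/\lambda_k$. So the $v$-derivatives of high order tend to $0$, and $\Phi$ is polynomial along $\exp(\hy,vE_v)$, where $\hy=\lim\hy_k$. By Proposition \ref{walker}, $\hy\in\bs(y)Q$. Passing to $\bs(y)$ rescales $v$ and multiplies the curve by a polynomial curve in $Q$. The assertions on $C$ hold for small $v$, hence for all $v$.

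(2) We can write $f\bs(y)\in\hw\, e^{\rho S_v}Q$ with $\hw$ bounded. Along $\exp(\hw,sE_v)$, $v$ is proportional to $s/(1\pm\rho s)$. By (1) and \eqref{density}, $C$ would be unbounded near a pole of this function. So $\rho$ is bounded.

(3) By (2), $|C_m(\hw)|\asymp\lambda^{m-5}\alpha^{2-m}$. Hence
\begin{equation}\label{weights}
\lambda^2\alpha\gtrsim1\ \text{ if }m=3,\qquad\lambda\alpha^2\gtrsim1\ \text{ if }m=4 .
\end{equation}
In both cases $\nu_k=\lambda_k^2/\alpha_k\to0$. By (2) again, $\gamma_y$ is defined for $|v|\le\delta_0/\nu_k$, and $f_k$ maps each compact segment to a short geodesic arc.
\end{proof}

The proof of (2) uses only the assertions on $C$ in (1). It also shows that $\lambda$ and $\alpha$ stay comparable to their initial values for $|v|\le\delta_0/\nu$. We call $\gamma_y$ \emph{recurrent} if it accumulates at $y$ both as $v\to+\infty$ and as $v\to-\infty$.

\begin{proposition}\label{rec}
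Typical points with a recurrent line are dense in $B$.
\end{proposition}

\begin{proof}
Otherwise, shrink $B$ so that it contains none. Choose a section $D=\{v=\text{const}\}$ on which almost every point is typical. Two typical lines which meet coincide, by Lemma \ref{lines}(1). Up to a null set, $D$ is a countable union of measurable sets $F$, each consisting of points whose forward (or backward) half-line never returns to a small disc containing $F$. The lines through such an $F$ are pairwise disjoint.

For $F'\subset F$ on which $\lambda\le1$, put $E(F')=\{f\gamma_y(v):y\in F',\ |v|\le\delta_0/\nu(y)\}$. The Jacobian of $(y,v)\mapsto\gamma_y(v)$, read in the frames $\exp(\bs(y),vE_v)$, equals $1$ for small $v$. It is analytic in $v$, because the variation equations are linear with polynomial coefficients. So it is always $1$, and
\begin{equation}\label{tube}
\vol E(F')\asymp\int_{F'}\lambda^3/\nu=\int_{F'}\lambda\alpha .
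\end{equation}

\emph{Step 1: $m=4$ and $\lambda_k\alpha_k\to0$.} If $m=3$, then \eqref{weights} and \eqref{tube} contradict the finiteness of $\vol M$. So $m=4$. If $\lambda\alpha\ge\eta$ and $\lambda\le\epsilon$ on $F'$, then $0<|C|\lesssim\epsilon/\eta^2$ on $E(F')$. The volume of $\{0<|C|\le t\}$ tends to $0$ with $t$. So $\lambda_k\alpha_k\to0$ in measure on $D$, and after extraction almost everywhere on $B$.

\emph{Step 2: the geometry is polynomial along the leaves.} Take a point $y$ which is typical for the extracted sequence, and where $\lambda_k\alpha_k\to0$. In Lemma \ref{lines}(2), the diagonal factor and its inverse are bounded by powers of $1/\lambda_k$, hence so is $\bn\,\Phi(\bs(y))$. The orbit map of a unipotent group with trivial stabilizer is a closed algebraic embedding \cite{R}. So $\bn$, and therefore $\mu_k$, is bounded by a power of $1/\lambda_k$.

Now $\Ad(\ba_k)$ contracts $\fn$ by a positive power of $\lambda_k$. Call \emph{$\fn$-path} a concatenation of flows of fields $\omega^{-1}(Y)$, $Y\in\fn$. As in Lemma \ref{lines}(1), every $\Phi_j$ is polynomial in the times of the $\fn$-paths issued from $\hy=\lim\hy_k$.

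\emph{Step 3: Lemma \ref{centre} applies.} By Lemma \ref{lines}(2), $f_k\hy\in\hw\,e^{\rho S_x}Q_0$ with $\hw$ bounded. Along $\exp(\hw,s'E_x)$, the component $C_4$ is $(ds/ds')^3$ times a nonzero polynomial in $s=s'/(1\pm\rho s'/2)$. It would be unbounded near a pole, so $\rho$ is bounded and can be absorbed in $\hw$. The derivatives $E_x^iC_4$ are invariant under $\exp\langle N,S_u\rangle$, by \eqref{leaf}. Consequently
$$|E_x^iC_4(\hy)|\lesssim\lambda_k^{i+1}\alpha_k^2\longrightarrow0\qquad(i\geq1).$$
So $C_4$ is constant along $\exp(\hy,sE_x)$. By \eqref{leaf}, $j'/j$ is a polynomial, hence $j$ is constant. Thus $\hy\in\bs(y)Q_0$, $H_{vv}=0$, and $C_4(\bs)$ is constant on the leaf.

By polynomiality, $C$ is constant along all $\fn$-paths issued from $\bs(y)$. These conclusions extend by continuity to every $y\in B$. Shrink $B$ so that Lemma \ref{centre} applies.

\emph{Step 4: the volume contradiction.} Let $V$ be the projection of all $\fn$-paths issued from $G\,\bs(B)$. Along them $\kappa$ has values in $\RR S_u$, and $[\fn,E_u]\subset\mathfrak q+\fn$. So when the origin of a path moves along $\partial_u$, the variation field stays congruent to $E_u$ modulo $\mathfrak q+\fn$. If $\hy(u)$ is the endpoint, the section $\exp(\hy(u),xE_x+vE_v)$ therefore defines a chart, and a metric for which $\ell$ is parallel. Hence $V$ is open, and Lemma \ref{centre} applies on all of $V$.

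The two pole arguments above show that these frames are bounded modulo $Q_0$. Equivalently, the logarithm of the ratio of $g$ to a Walker metric has bounded derivative along $\ell^\perp$. Let $e$ now be the unit field orthogonal to $\ell$ and $\xi$. Its flow is complete on $V$, since the leaves contain discs of uniform size, and it has bounded divergence by \eqref{change}. Write the section of Lemma \ref{centre} as $\varphi e$. Then $e(\varphi)=1+O(\varphi)$. An orbit of unit length thus spends a time $O(\epsilon)$ in $\{|\varphi|\le\epsilon\}$, and this set has volume $O(\epsilon)$.

Let $F_\epsilon=\{y\in F:\epsilon\le\lambda\le2\epsilon\}$. The section $\varphi e$ is $G$-invariant and constant along lines, so $|\varphi|\lesssim\epsilon$ on $E(F_\epsilon)$. By \eqref{weights} and \eqref{tube}, $\epsilon^{1/2}\operatorname{area}(F_\epsilon)\lesssim\epsilon$. Summing dyadically, the area of $\{y\in F:\lambda\le\epsilon\}$ is $O(\epsilon^{1/2})$, uniformly in $f$. This contradicts $\lambda_k\to0$.
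\end{proof}

\subsection{The metric is a pp-wave}

\begin{proposition}\label{pp}
After shrinking $B$, we may assume that $H=H(u,x)$. The field $K=\partial_v$ spans an ideal of $\fk$, and $\fk/\RR K$ is $\RR$ or $\mathfrak{aff}(\RR)$. This quotient acts faithfully on the coordinate $u$, and the local orbits are transverse to the leaves.
\end{proposition}

\begin{proof}
A field $Z\in\fk$ preserves the class of Walker metrics, so $L_Zg_0=2a(u)g_0$. This equation gives
\begin{gather}
Z=\phi\,\partial_u+(ax+b)\partial_x+Z^v\partial_v,\qquad Z^v=(2a-\phi')v-\tfrac12a'x^2-b'x+d,\notag\\
Z(H)+2(\phi'-a)H+2\partial_uZ^v=0,\label{k1}
\end{gather}
with $\phi,a,b,d$ functions of $u$. Differentiating \eqref{k1} in $v$, we get
\begin{equation}\label{k2}
Z(H_v)+\phi'H_v+2(2a'-\phi'')=0 .
\end{equation}

\emph{Step 1: lines lie in local orbits.} Let $\gamma_y$ be typical and recurrent. If $\ell$ is not tangent to the local orbit at $y$, then $y$ and a nearby point of $\gamma_y$ have values of $\Phi$ in distinct $P$-orbits. (Here we use properness and the triviality of stabilizers.) These values have semialgebraic neighbourhoods in $\mathcal K$ with disjoint $P$-saturations. The polynomial curve of Lemma \ref{lines}(1) visits both saturations at arbitrarily large times, which is impossible.

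By density, at each $y\in B$ there is a unique $Z\in\fk$ with $Z(y)=\partial_v$. On the line it equals $(1+\tau v)\partial_v$, with $\tau=2a-\phi'$. Suppose that $\gamma_y$ is recurrent and, say, $\tau>0$. Take a return near $y$ at a time $v_1<-1/\tau$, and the corresponding field $Z_1$. Its coefficient is an increasing affine function of $v$, since $v$ is characterized up to affine changes by \eqref{density}. By Lemma \ref{finite}, its forward orbit stays in $U$. At $y$ it is thus a multiple of $Z$. But its coefficient has no zero beyond $v_1$, a contradiction.

So $2a=\phi'$ at $y$, for all $y\in B$. The invariance of $C_m$ gives $2a+\phi'=0$ or $a+2\phi'=0$ there. Hence $\phi=\phi'=a=b=0$ at $u(y)$. We obtain a smooth family $Z_w\in\fk$, with $Z_w$ tangent to $\ell$ along the leaf $u=w$. On that leaf,
$$\partial_wZ_w\equiv-(a'x+b')\partial_x\pmod\ell .$$

\emph{Step 2: $a'(w)=b'(w)=0$ for $Z_w$.} Otherwise, on a smaller box, the leaves lie in local orbits. On the leaf $u=w$ the function $Z^v$ is nonconstant, so \eqref{k2} gives $H_{vv}=0$ and $\phi''=2a'$. Differentiate in $u$, at $u=w$, the equations expressing the invariance of $H_{vx}\,dx\wedge du$ and of $C_m$. We obtain
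$$(a'x+b')H_{vxx}+3a'H_{vx}=0,\qquad(a'x+b')\partial_xC_m+(m+1)a'C_m=0.$$
If $a'=0$ for $w$ in an interval, then Lemma \ref{centre} applies on a smaller box. The invariance of $x_0(u)$ reads $ax_0+b=\phi x_0'$. Differentiating gives $b'=0$, a contradiction.

So we may assume $a'\neq0$. Then $C_m$ is a multiple of $(x-x_0)^{-m-1}$ on each leaf. Take $y$ typical, and write $f_k\bs(y)\in\hw Q$ as in Lemma \ref{lines}(2). Follow $\exp(\hw,sE_x)$ for $|s|\le\delta_0$. While this curve stays over the local orbit, $x-x_0$ is a homographic function of $s$, with a zero $s_0$ and a pole $s_1$ (possibly infinite). By \eqref{leaf},
$$C_m=\text{const}\cdot(1-s/s_0)^{-m-1}(1-s/s_1)^{m-5}.$$

The curve cannot leave the orbit before reaching $s_0$ or $s_1$. Indeed, $\Phi=\bp(s)\Phi(\bs(y))$ along it, with $\bp(s)\in Q$. The diagonal part of $\bp(s)$ is determined by $C_m$ and $\frac d{ds}\log|x-x_0|$, so it converges. Orbits of unipotent groups are closed \cite{R}, so the limit of $\Phi$ lies in the same $P$-orbit.

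Now $|1/s_0-1/s_1|\asymp1/\lambda_k$. For large $k$, one of $s_0,s_1$ lies in $(-\delta_0,\delta_0)$, and $C$ is unbounded there. This is absurd.

\emph{Step 3.} By Step 2, $\RR Z_w$ does not depend on $w$. It is spanned by a field $d(u)\partial_v$. By \eqref{k1}, $H_v$ depends only on $u$, and a change of coordinates makes it zero. So $m=4$. By \eqref{k2}, $2a-\phi'$ is constant for every $Z\in\fk$, and $\RR K$ is an ideal.

If $\phi\equiv0$, two $x$-derivatives of \eqref{k1} give $(ax+b)H_{xxx}=0$, whence $Z\in\RR K$. So $\fk/\RR K$ acts faithfully on $u$. It has dimension at most $2$, and is nonabelian if the dimension is $2$. It is not zero: a recurrent line returns to its own local orbit, and would be closed if $\fk=\RR K$. Shrink $B$ so that some $\phi$ does not vanish.
\end{proof}

\subsection{All lines are complete}
Write $B=D\times(-\epsilon,\epsilon)$, and extend $g_0$ to $X=D\times\RR$ by the same formula.

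\begin{lemma}\label{plaques}
Take any point of $B$ as origin. There is $\delta>0$ such that, for every open interval $I\subset(-\delta,\delta)$, a subsequence of $(f_k)$ admits frames $\hy_k\to\hy$ satisfying \eqref{hol}, with the following property. Computed in $X$, the map $(s,t)\mapsto\pi\exp(\hy,sE_x+tE_v)$ is a diffeomorphism from a strip $\{|s|\le s_0\}$ onto a neighbourhood of $\{|x|\le\delta\}$ in a leaf with $u\in I$. It sends the curves $s=\text{const}$ to lines.
\end{lemma}

\begin{proof}
The orbits of Lemma \ref{est} become tangent to the leaves as $\lambda\to0$. So for large $k$, the set where $u\in I$, $\lambda_k$ is small enough and $|q_k|\ge L$ has volume $O(|I|/L^2)$. The box $\{u\in I,\ |x|\le c/L\}$ has volume $\asymp c|I|/L$. Fix $c$ small, then $L$ large. The middle half of the box contains points $y_k$ with $\lambda_k\to0$ and $|q_k|\le L$.

The limit frame lies in $\bs Q$. Along a leaf, $\bs^*\omega=E_x\,dx+E_v\,dv$, as in Minkowski space. The limit map is therefore $x=x(y)+s/\sigma$, $v=t/\sigma^2+\psi(s)$, where $\sigma=1\pm qs/2$ and $\psi$ is smooth. Take $\delta=c/L$ and $s_0=4\delta$.
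\end{proof}

\begin{proposition}\label{complete}
The inclusion of $B$ extends to a conformal immersion $\Theta:X\to M$.
\end{proposition}

\begin{proof}
Take any point of $D\times\{0\}$ as origin, and let $T>0$. It suffices to continue the inclusion along its line up to $v=T$. Negative times are symmetric.

\emph{Step 1: continuation along a plaque.} Consider the plaque of $\hy_k$, computed in $X$, over a rhombus $|s|/s_0+|t|/t_0\le1$. Here $t_0$ is arbitrary and $k$ is large. The local orbits contain the lines and are transverse to the leaves. So the plaque is foliated by curves, $C^1$-close to $s=\text{const}$, which lie in local orbits. Followed towards $t=0$, they stay in the rhombus.

Suppose that $\Theta$ is defined along the part $|t|<t_1$. This part is convex, so $\Theta$ maps $\exp(\hy_k,sE_x+tE_v)$ to the same expression computed in $\hM$. The latter is defined on the whole rhombus. Lemma \ref{cont} extends $\Theta$ to $|t|=t_1$, hence slightly beyond. So $\Theta$ is defined along the whole plaque.

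\emph{Step 2: a first obstruction.} Put $\Lambda=2T/\delta^2$ and $\vartheta=v-\Lambda'u+\Lambda x^2$. For large $\Lambda'$, $\vartheta$ is a time function, since $g_0(d\vartheta,d\vartheta)=-2\Lambda'-H+4\Lambda^2x^2$. Choose the plaque so that it contains a graph $u=\varphi(x,v)$ over $\{|x|\le\delta,\ 0\le v\le2T\}$, with $0<\varphi<T/\Lambda'$. The compact set
$$\mathcal R=\{v\geq0,\ u\le\varphi(x,v),\ \vartheta\le T\}$$
contains our segment of line. On it, $|x|<\delta$ and $v<2T$.

Continue $\Theta$ from the plaque along the curves directed by $-\partial_u$. If this does not reach all of $\mathcal R$, let $h$ minimize $\vartheta$ among the points not reached. It lies neither on the plaque nor in $B$. So $\Theta$ is defined on the part $\mathcal H=\{\vartheta<\vartheta(h)\}$ of a neighbourhood of $h$, and does not extend to $h$.

Every causal curve in $\mathcal H$ ending at $h$ has an image of infinite length. Otherwise $\Theta\circ\bs$ would converge along it, by Lemma \ref{finite}. Being Lipschitz for the metric defined by $\omega$, this map would have a limit at $h$. Lemma \ref{cont}, applied to the line through $h$, would then extend $\Theta$.

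\emph{Step 3: causality.} Let $h_i\to h$ in the timelike past of $h$. Consider the past-directed causal curves of length $\le\delta_0$ issued from $\Theta(h_i)$. They lift from $h_i$, and the lifts converge uniformly to $h$. Indeed, lifts reaching a fixed level below $\vartheta(h)$ would subconverge to a causal curve ending at $h$, with an image of finite length.

After extraction, the timelike geodesics among these curves sweep out a fixed nonempty open set $O\subset M$. We get conformal right inverses $\psi_i:O\to X$ of $\Theta$ which converge to the constant $h$. But $\Phi(\bs(X))\subset\mathcal K$. By properness, the images under the $\psi_i$ of any frame over $O$ are bounded. So at each point the Jacobians of the $\psi_i$ are bounded below. By Fatou's lemma, this contradicts $\vol\psi_i(O)\to0$.
\end{proof}

\subsection{The lines fill up tori}

\begin{proposition}\label{tori}
There is an embedded $U_0=\TT^2\times[-\epsilon,\epsilon]\subset M$, made of proper points, near which $[g]$ contains $g_0=2\,du\,dv+dx^2+H(x)du^2$, with $H'''\neq0$. Here $\TT^2$ is the quotient of the $(u,v)$-plane by a lattice, and the orbits of $K=\partial_v$ are dense in the tori $\Sigma_x=\TT^2\times\{x\}$.
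\end{proposition}

\begin{proof}
We use a commutator argument familiar from Riemannian flows \cite{Ca}. Let $\mathcal G$ be the simply connected group with Lie algebra $\fk$, and $\bar{\mathcal G}=\mathcal G/e^{\RR K}$. An element whose image in $\bar{\mathcal G}$ is near the identity acts on $D'\times\RR$, for a smaller disc $D'$. Call it a \emph{period} if it leaves $\Theta$ invariant. Periods form a discrete set. A recurrent line provides periods whose images in $\bar{\mathcal G}$ tend to the identity. These images are nontrivial, because typical lines are not closed.

We claim that the images of small periods lie in a one-parameter group. We may assume that $\bar{\mathcal G}$ is the affine group. The preimage $\mathcal G'$ of its derived group is abelian. If two small periods have noncommuting images, one of them, $\gamma$, lies outside $\mathcal G'$, and their commutator $\eta\in\mathcal G'$ has a nontrivial image. The iterated commutators $(\Ad\gamma-1)^i\eta$ are then nontrivial periods tending to the identity. This proves the claim.

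Let $\mathcal G_2$ be the two-dimensional preimage of this one-parameter group, and $I$ a short arc transverse to its orbits. Using one period, the map $(\gamma,y)\mapsto\Theta(\gamma y)$ extends periodically to a conformal immersion of $\mathcal G_2\times I$. Its group of periods is discrete and not cyclic. Discrete subgroups of the connected affine group are cyclic, so $\mathcal G_2=\RR^2$ and the periods form a lattice. Since the stabilizers of $\Phi$ are trivial, the quotient tori are embedded.

Choose one which is transverse to the leaves, and complete $K$ to a basis $K,Y$ of the Lie algebra of $\mathcal G_2$. The metric with $g_0(K,Y)=1$ is a $\TT^2$-invariant Walker metric. It has the stated form, with $Y=\partial_u$.
\end{proof}

We now take $g=g_0$ near $U_0$. The tori $f\Sigma_x$, $f\in G$, are closures of lines of the quadruple root of $C$. \emph{Any two of them are therefore equal or disjoint.}

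\subsection{The images of the tori become lightlike}

\begin{proposition}\label{null}
If $f_k\to\infty$ in $G$ and $y_k\in U_0$, then the images under $f_k$ of the planes tangent to the tori at $y_k$ do not converge to a Lorentzian plane.
\end{proposition}

\begin{proof}
Suppose that they do, and that $y_k\to y$. Identify a neighbourhood of $U_0$ with its image under $f_k$, so that $g=\lambda^2g_0$. At $y_k$, the null frame of $\bs$ is $(\nu z',\lambda e',\alpha n')$, where $(z',e',n')$ is a bounded null frame of $g$. We first show that $\Up=d\log\lambda$ is bounded there. Lemma \ref{lines}(2) holds at all points of the tori, so $|\Up(K)|\lesssim|K|$ everywhere. This bounds $\Up(z')$.

Let $c_k$ be the null geodesic from $y_k$ in direction $n'$. Let $h_k$ express its $g_0$-projective parameter in terms of its $g$-projective parameter. We claim that $h_k\to0$ uniformly on $[-\delta_0,\delta_0]$, with no pole. Otherwise, some arc of $c_k$ of fixed $u$-length near $y$ has bounded speed in $f_kU_0$. This arc crosses a plaque given by Lemma \ref{plaques}. At the crossing point, \eqref{hol} shows that the speed tends to infinity, a contradiction. The claim implies that $\alpha\to\infty$, and that $\Up(n')=-h_k''(0)/2h_k'(0)$ is bounded.

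Suppose that $r=|\Up(e')|\to\infty$. Put $\psi=\Up(K)=\frac13\dv_gK$. Since $K$ is $g_0$-parallel, \eqref{change} gives at $y_k$
$$|K|\asymp\nu,\qquad|\nabla K|\lesssim\nu r,\qquad d\psi=-\tfrac12r^2K^\flat+O(\nu r).$$
As $K$ is conformal, $(K,\nabla K,d\psi)$ solves a linear differential equation along $c_k$, with coefficients given by the curvature of $g$ and its derivatives. Divide by $\nu r^2$ and pass to the limit. The limit solution has $K(s)=O(s^2)$ and $\psi'(0)\neq0$. This contradicts $|\psi|\lesssim|K|$.

So $f_k\bs(y_k)=\hw_k\,\ba(\nu,\lambda,\alpha)$ with $\hw_k$ bounded and $\alpha\to\infty$. If $\lambda\gtrsim1$, consider the points $\pi\exp(\exp(\hw_k,tE_v),sE_x+s'E_u)$ for $t,s,s'$ in a small fixed interval. They fill a ball of fixed size. Their preimages stay in a fixed compact neighbourhood of $U_0$ made of proper points. This contradicts Lemma \ref{dicho}.

So we may assume $\lambda\to0$. On the torus through $y_k$, both $n$ and $K$ are translation fields. Since $\nu\alpha=\lambda^2$, Minkowski's theorem gives a nonzero lattice vector $sn+tK$ with $|s|\lesssim\lambda/\alpha$ and $|t|\lesssim\lambda/\nu$. Its constant value $W$ under $\bs^*\omega$ satisfies $\exp(\bs(y_k),W)=\bs(y_k)$, and
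$$W=tE_v+s\big(E_u+O(1)N+O(1)S_u\big).$$
Thus $W'=\Ad(\ba(\nu,\lambda,\alpha))W$ is nonzero, tends to $0$, and satisfies $\exp(\hw_k,W')=\hw_k$. This is impossible for bounded frames.
\end{proof}

\subsection{Conclusion}
By Proposition \ref{null}, for $f$ outside a compact subset of $G$, the tori $f\Sigma_x$ are transverse to all vectors in a fixed cone around $\xi$. We compare them as in Haefliger's study of compact leaves \cite{H}.

Let $W$ be a compact region, in $M$ or in a cover, bounded by such transverse tori. Suppose that $W$ contains a $\xi$-orbit of length $1$. Deform its middle half, with fixed endpoints, through curves tangent to the cone. These curves stay in $W$, since a first contact with $\partial W$ would be tangential. They fill a definite volume. So there is $v_0>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $\vol W<v_0$, then $\partial W$ is disconnected. If it consists of two tori, then $W$ is their product with an interval, fibred by $\xi$-orbits of length $\le1$.
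\end{itemize}

Put $\Sigma=\Sigma_0$. The tori are cooriented by $\partial_x$, in a $G$-invariant way. Disjoint connected cooriented surfaces represent only finitely many homology classes, since the dual graph of any finite family of them has first Betti number at most $b_1(M)$. So there are $f_i\to\infty$ preserving the class $[\Sigma]$.

If $[\Sigma]=0$, put $\bar M=M$. Otherwise, let $\bar M$ be the infinite cyclic cover dual to $[\Sigma]$, with deck generator $\tau$. Lift $U_0$, and lift the $f_i$ so that $f_i\Sigma$ lies between $\Sigma$ and $\tau\Sigma$. These lifts commute with $\tau$.

The tori in this class separate $\bar M$. \emph{Any infinite family of such transverse tori in a compact subset of $\bar M$ contains a monotone nested sequence.} In the cyclic cover this holds because they all separate the two ends. In $M$, the sides not containing a base point are nested or disjoint, and $(*)$ bounds the number of disjoint ones. In a monotone sequence, the volume between two far terms tends to $0$, so they bound a product by $(*)$.

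\subsubsection{An invariant copy of $\TT^2\times\RR$}
Apply this to the $f_i\Sigma$, extracting so that their coorientations agree. For a suitable $h=f_i^{-1}f_j$, the map $h$ sends the positive side of $\Sigma$ into itself, and $\Sigma$ and $h\Sigma$ bound a product $W$. The union $\Omega$ of the $h^lW$, $l\in\ZZ$, is homeomorphic to $\TT^2\times\RR$.

If $\Omega$ is relatively compact in $\bar M$, let $\Gamma=\langle h\rangle$. Otherwise some $h^l\Sigma$ passes $\tau\Sigma$, and $\Omega=\bar M$. In that case, let $\Gamma$ be the group of all lifts of elements of $G$ preserving $[\Sigma]$. We shrink $U_0$ so that it lies in $\Omega$.

Call a sequence $\gamma_i\in\Gamma$ \emph{admissible} if it tends to infinity in $G$ and the $\gamma_i\Sigma$ stay in a compact subset of $\bar M$. Admissible sequences exist. In the first case take $h^i$, since $\vol(h^iW)\to0$, and in the second take $f_i$. If $(\gamma_i)$ is admissible, so are $(\gamma_i^{-1})$ and $(\gamma_i\gamma)$ for $\gamma\in\Gamma$. In the second case this holds because $\Gamma$ preserves the order of the tori and commutes with $\tau$.

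\subsubsection{The action on homology}
The group $\Gamma$ acts on $H_1(\Omega;\ZZ)=\ZZ^2$ by a representation $\rho$. Let $\mathbf k\in H_1(\Omega;\RR)$ be the asymptotic cycle of the linear flow of $K$ on the tori $\Sigma_x$. It is nonzero. We claim that
\begin{equation}\label{final}
\rho(\gamma_i)\mathbf k\longrightarrow0\quad\text{for every admissible sequence.}
\end{equation}
It suffices to prove this along a subsequence.

By \eqref{weights}, $|\gamma_{i*}K|=\lambda^2/\alpha\lesssim\lambda^{5/2}$ on $U_0$. By Lemma \ref{dicho}, $\int_{U_0}\lambda^3\to0$. So there are $x_i$ such that the mean of $|\gamma_{i*}K|$ over $\Sigma_{x_i}$ tends to $0$. After extraction, the tori $\gamma_i\Sigma_{x_i}$ are distinct and monotone. By $(*)$, they all project onto a fixed one, along $\xi$-orbits of length $\le1$ contained in $\Omega$. These projections have uniformly bounded derivatives. Hence every closed $1$-form on the fixed torus, evaluated on $\rho(\gamma_i)\mathbf k$, tends to $0$. This proves \eqref{final}.

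Let $(\gamma_i)$ be admissible and $\gamma\in\Gamma$. The matrices $\rho(\gamma_i)$ have determinant $\pm1$, and in the limit they send both $\mathbf k$ and $\rho(\gamma)\mathbf k$ to $0$. So these two vectors are proportional. Thus $\rho(\gamma)\mathbf k=\chi(\gamma)\mathbf k$ for a character $\chi:\Gamma\to\RR^*$. By \eqref{final}, both $\chi(\gamma_i)$ and $\chi(\gamma_i^{-1})$ tend to $0$, which is absurd.

The second case of Lemma \ref{dicho} is therefore impossible. This completes the proof of Theorems \ref{strong} and \ref{main}.

\end{document}
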